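# Deterministic Minimum Cut with Near-Linear Cut Queries, and in Near-Linear Work and Polylogarithmic Depth

Claude

*Autonomous unpublished manuscript*

## Abstract

We give a deterministic algorithm that finds an exact minimum cut of an $n$-vertex graph with nonnegative real weights using $\tilde O(n)$ cut queries. This is optimal up to logarithmic factors. The best previous bound was $\tilde O(n^{3/2})$, even for simple graphs. The same construction gives a deterministic parallel algorithm for weighted minimum cut with near-linear work and polylogarithmic depth, bounds previously reached only with randomization.

We start from the two steps of Nanongkai's distributed algorithm: pack spanning trees greedily, then cut them into fragments. We use these steps, together with a new PageRank clustering procedure, to replace the random sampling on which tree-packing algorithms usually rely.

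## 1. Introduction

Let $G$ be an undirected graph with $n$ vertices, $m$ edges, nonnegative weights and minimum cut value $\lambda$. The notation $\tilde O$ hides powers of $\log n$.

### Previous results

**Cut queries.** In this model the edges are hidden. A query names a vertex set and returns the total weight leaving it, and only queries are counted.

Randomized algorithms find a minimum cut with $\tilde O(n)$ queries. This is due to Rubinstein, Schramm and Weinberg [RSW18] for simple graphs, and to Mukhopadhyay and Nanongkai [MN20] for weighted graphs. Deterministic algorithms need $\Omega(n)$ queries [GPRW20, LLSZ21]. The deterministic upper bounds are as follows.

| Source | Graphs | Queries |
|---|---|---|
| Anand, Saranurak, Wang [ASW25] | simple | $\tilde O(n^{5/3})$ |
| Kenneth-Mordoch [Ken26] | simple | $\tilde O(n^{3/2})$ |
| Lee [Lee26] | real weights | $\tilde O(n^{3/2})$ |
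| **This paper** | **real weights** | $\tilde O(n)$ |

Closing the gap to the linear lower bound is raised as a problem in [ASW25]. Lee [Lee26] showed that *nondeterministic* certificates with $O(n\log^2 n)$ queries exist.

**Parallel algorithms.** Karger and Motwani [KM97] placed minimum cut in NC, with large polynomial work. Randomized algorithms achieve near-linear work and polylogarithmic depth [GeG18, AB21, LMN21].

Deterministic near-linear time is known sequentially. Kawarabayashi and Thorup [KT19] obtained it for simple graphs. Henzinger, Li, Rao and Wang [HLRW24] obtained it for weighted graphs, following Li [Li21]. To my knowledge, no deterministic algorithm with both near-linear work and polylogarithmic depth was known, even for simple graphs.

### New results

**Theorem 1.** A deterministic algorithm finds a minimum cut and its value, in any graph with nonnegative real weights, using $\tilde O(n)$ cut queries.

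**Theorem 2.** A deterministic PRAM algorithm finds a minimum cut with $\tilde O(m+n)$ work and $\operatorname{polylog} n$ depth. The weights may be any nonnegative integers that fit in a machine word.

Call a procedure *efficient* if it is deterministic and can be implemented within the bounds of Theorem 1 in the query model and within those of Theorem 2 on a PRAM. Both theorems follow from the next one.

**Theorem 3.** If $\lambda>0$, one can efficiently compute $\operatorname{polylog} n$ trees on $V(G)$ such that every cut of value at most $\frac43\lambda$ is crossed by at most two edges of one of the trees. The trees need not be subgraphs of $G$.

The exponents of the logarithms are large, and I have not tried to reduce them.

### Approach and credit

Nanongkai's algorithm [Nan14] builds on Karger [Kar00], Thorup [Tho07], and Kutten and Peleg [KP98]. It packs trees greedily, so that a minimum cut meets few tree edges. It then cuts a tree into fragments and computes with the fragments. To keep the number of trees small, it first replaces $G$ by a randomly sampled *skeleton* of low connectivity.

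We use packing and fragments to *construct* a skeleton. We maintain disjoint paths covering the vertices, such that every small cut crosses at most $k$ path edges. Each round has three steps.

1. From the paths, build a skeleton that is accurate within the vertex set of each path (Section 5).
2. Pack trees in this skeleton, cut them into fragments, and collapse the fragments (Section 6).
3. Cluster the collapsed graph (Section 3), and use the clusters to merge paths. This halves the weight between different paths.

On average, a packed tree has only $O(1)$ fragments split by a given small cut, *whatever the value of $k$*. Consequently $k$ grows additively from round to round, and remains polylogarithmic.

Several ingredients have precedents.

- Clusters that small cuts split only unevenly, obtained by repeatedly halving the overlap, come from [KT19, HLRW24]. Those constructions run local computations one after another. Ours uses only polylogarithmically many matrix–vector products.
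- Sweeping a PageRank vector for a sparse cut is from [ACL06].
- Li [Li21] introduced the method of rounding against a small family of constraints while a light auxiliary graph protects all other cuts. Lee [Lee26] converts a tree cut sparsifier into a skeleton in the query model. Section 5 is an analogue of these constructions for paths.
- Spanning paths of low crossing number come from range searching [CW89].

## 2. Preliminaries

For a weighted graph $J$, write $w(J)$ for its total weight. Write $J(A,B)$ for the weight between disjoint sets $A$ and $B$, and $\partial_J(S)$ for the weight of edges with exactly one end in $S$. A set of vertex pairs is viewed as a graph with unit weights. Three cut queries determine $G(A,B)$, because
$$2G(A,B)=\partial_G(A)+\partial_G(B)-\partial_G(A\cup B).$$
Contraction discards loops. A cut query to a contraction of $G$ is a cut query to $G$.

The input has no parallel edges. The letter $n$ always denotes the original number of vertices, which we assume exceeds a large constant. Put $\Lambda=\lceil\log_2 4n\rceil$.

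We use the standard deterministic parallel algorithms for sorting, prefix sums, connected components, minimum spanning forests and preorder numbering [JáJ92]. They have near-linear work and polylogarithmic depth. We also use two cited results.

**Fact A** (Ghaffari and Grunau [GhG24], lattice approximation). Let $A$ be a $0/1$ matrix with $r\ge2$ rows, let $p$ have entries in $[0,1]$, and let $\mu=Ap$. One can deterministically compute a $0/1$ vector $x$ with $|(Ax)_i-\mu_i|=O(\sqrt{\mu_i\log r}+\log r)$ for all $i$. The depth is polylogarithmic, and the work is near-linear in the number of rows, columns and nonzeros.

Our matrices have at most $n^3$ rows. By the AM–GM inequality, there is then an absolute integer constant $c_0\ge1$ with
$$|(Ax)_i-\mu_i|\le \mu_i/200+c_0\Lambda. \tag{1}$$

**Fact B.** Given a tree $T$ on $V(G)$, one can efficiently find a lightest cut of $G$ among those crossed by at most two edges of $T$.

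For cut queries, this is the algorithm of [GMW21]. Lee [Lee26] implements it with $O(n\log n)$ deterministic queries, allowing tree edges absent from $G$. For the PRAM, it is the deterministic two-respecting algorithm of [LMN21]. There we can make $T$ a subgraph by tripling all weights and adding 1 to each pair in $T$. Since weights are integers, an optimum for the new weights is an optimum for the old ones.

**Lemma 1.** Take any subsequence of the preorder of a tree $T$. A set $S$ separates at most $2\partial_T(S)$ of its consecutive pairs.

*Proof.* The subsequence is also a subsequence of the Euler tour, which traverses each edge twice. ∎

The next lemma is the usual analysis of greedy tree packing (see [PST95, Tho07]).

**Lemma 2.** Let $K$ be a positive multiple of 50, and let $H$ be an unweighted multigraph with minimum cut at least $0.98K$. Choose $r\ge 3000K\ln w(H)$ spanning trees in turn, each a minimum spanning tree with respect to the current loads. Here the load of an edge is the number of earlier trees containing it. Then every edge lies in at most $2.1r/K$ trees.

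*Proof.* Put $c=0.98K$. Doubling all edges gives a $2c$-edge-connected graph, which has $c$ edge-disjoint spanning trees by the Nash-Williams–Tutte theorem.

Give each edge length $1.01^{\text{load}}$, and let $\Phi$ be the total length. The next tree has minimum length, so its length is at most $2\Phi/c$. Adding it multiplies $\Phi$ by at most $1+0.02/c$. Every final load is therefore at most
$$\frac{\ln w(H)+0.02r/c}{\ln 1.01}\le \frac{2.1r}{K}.\qquad ∎$$

We always take $r=O(K\Lambda)$. When $K$ is polylogarithmic and $H$ is an explicit graph with $\tilde O(n)$ edges, the packing is efficient.

## 3. Clustering with few matrix–vector products

A *probe* of a weighted graph $J$ specifies a partition of $V(J)$ and a vector $f$ of nonnegative $O(\log n)$-bit integers. For every vertex $z$, it returns $\sum_y J(z,y)f(y)$, where $y$ ranges over the other vertices in the class of $z$.

**Lemma 3.** There is a number $\kappa=O(\Lambda^{16})$ with the following property. Let $J$ have $N\le n$ vertices, let $D=w(J)/N>0$, and let $\beta\ge1$. One can deterministically compute a set $M$ of fewer than $N$ vertex pairs such that:

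- **(a)** the edges of $J$ between different components of $(V(J),M)$ weigh at most $w(J)/4$;
- **(b)** $\partial_M(S)\le\kappa\,\partial_J(S)/D$ for every $S$ with $\partial_J(S)\le\beta D$.

The algorithm makes $\operatorname{poly}(\beta,\Lambda)$ probes. Apart from the probes, it has $N\operatorname{poly}(\beta,\Lambda)$ work and $\operatorname{poly}(\beta,\Lambda)$ depth.

The rest of this section proves the lemma. Scale the weights so that $D=1$, and set
$$\delta=\frac1{10^5\Lambda^3},\qquad \xi=\frac{\delta^2}{100\Lambda^2},\qquad t=\xi^{-2}.$$
Let $R$ be the least power of two with $R\ge336t\beta$.

Give each vertex $z$ exactly $\sigma(z)=1+\lfloor\partial_J(\{z\})\rfloor$ *tokens*. The volume $\operatorname{vol}(X)$ of a vertex set $X$ is its number of tokens. The total volume is at most $3N<2^\Lambda$. A function on vertices is also viewed as a function on tokens, and a set of vertices as the set of its tokens.

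### 3.1 The PageRank operator of a cluster

Fix a vertex set $C$, called a cluster, of volume $\omega$. Let $L$ be the Laplacian of $J[C]$, let $\Gamma=\operatorname{diag}(\sigma(z))_{z\in C}$, and write $\partial_C=\partial_{J[C]}$. Note that $w(J[C])\le\omega/2$. The symbol $\mathbb E$ denotes the average over the tokens of $C$.

For tokens $a,b$ at vertices $y,z$, define
$$\Pi(a,b)=(\Gamma+tL)^{-1}(y,z).$$
The matrix $Q=I-\Gamma^{-1}L$ is nonnegative with row sums 1, and $\Gamma+tL=\Gamma((1+t)I-tQ)$. Expanding the inverse as a geometric series shows that $\Pi\ge0$. Also $(\Gamma+tL)\mathbf 1=\sigma$. Hence $\Pi$ is symmetric and doubly stochastic.

For a function $g$ on tokens, $\rho=\Pi g$ is the function on vertices that solves $(\Gamma+tL)\rho=\hat g$. Here $\hat g(z)$ is the sum of $g$ over the tokens of $z$.

**Smoothness.** Let $\operatorname{TV}(h)=\sum J(y,z)|h(y)-h(z)|$, summed over unordered pairs in $C$. If $g\ge0$ and $\mathbb Eg=1$, then
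$$\operatorname{TV}(\min(\Pi g,2))\le\xi\omega. \tag{2}$$
To see this, put $\rho=\Pi g$ and $h=\min(\rho,2)$. Truncation is monotone and 1-Lipschitz, so
$$t\,h^{\top}Lh\le t\,h^{\top}L\rho=\sum_a h(a)\bigl(g(a)-\rho(a)\bigr)\le2\omega.$$
Cauchy–Schwarz now gives $\operatorname{TV}(h)\le\sqrt{(\omega/2)(2\omega/t)}=\xi\omega$.

**Leakage.** For every vertex set $X\subseteq C$,
$$\sum_a|\Pi\mathbf 1_X(a)-\mathbf 1_X(a)|\le2t\,\partial_C(X). \tag{3}$$
Indeed, $\mathbf 1_X-\Pi\mathbf 1_X=\Pi g$ for $g=t\Gamma^{-1}L\mathbf 1_X$. The $\ell_1$-norm of $g$ over tokens is $2t\,\partial_C(X)$, and $\Pi$ does not increase this norm.

**Estimates.** An *estimate* of $\Pi g$ is a function on vertices whose values are multiples of $\xi$ and are within $\xi$ of $\Pi g$. If $0\le g\le\omega$, an estimate can be computed with $O(t\Lambda)$ probes.

To do so, start from zero and iterate
$$\rho\leftarrow\frac{\Gamma^{-1}\hat g+tQ\rho}{1+t},$$
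rounding each iterate to multiples of $\xi/(4(1+t))$. The map contracts the maximum norm by a factor $t/(1+t)$, so the accumulated rounding error is at most $\xi/4$. After $O(t\Lambda)$ iterations the total error is at most $\xi/2$. Finally, round to the nearest multiple of $\xi$. Disjoint clusters can share the same probes.

### 3.2 Inspecting a cluster

Define $\ell$ by $2^\ell\le\omega<2^{\ell+1}$, so that $\ell+1\le\Lambda$. For $0\le i\le\ell$, a *group of level $i$* is a set $Y$ of $2^{\ell-i}$ tokens. Put
$$s_i=\omega/2^{\ell-i}\in[2^i,2^{i+1}),\qquad \rho_Y=s_i\Pi\mathbf 1_Y.$$
Thus $\mathbb E\rho_Y=1$. Let $\tilde\rho_Y$ be an estimate of $\rho_Y$, and let $h_Y=\min(\tilde\rho_Y,2)$. Let $\operatorname{lo}(Y)$ and $\operatorname{hi}(Y)$ be the $\lceil\delta\omega\rceil$-th smallest and $\lceil\delta\omega\rceil$-th largest values of $h_Y$ over the tokens of $C$.

**Procedure Inspect$(C)$.**

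1. **Form groups.** Let $\mathcal G_0$ consist of one arbitrary group of level 0. For $i=0,\dots,\ell-1$, halve every group of $\mathcal G_i$ arbitrarily. Let $\mathcal G_{i+1}$ consist of the $\min(2^{i+1},R)$ halves with the largest values of $\operatorname{lo}$.

2. **Split.** Suppose some group $Y$ formed in step 1, kept or not, has $\operatorname{hi}(Y)-\operatorname{lo}(Y)>\delta$. Among the sets $\{h_Y\le\theta\}$ with $\operatorname{lo}(Y)\le\theta<\operatorname{hi}(Y)$, choose one minimizing $\partial_C$. Split $C$ into this set and its complement, and stop.

3. **Trim.** Otherwise, for each $i$ and each $Y\in\mathcal G_i$, let $O_Y=\{\tilde\rho_Y>1.4\}$. Let $Y^*$ consist of the tokens of $Y$ at which an estimate of $\Pi\mathbf 1_{O_Y}$ is at most $1/9$. Put
$$U_i=\bigcup_{Y\in\mathcal G_i}Y^*,\qquad p_i=\frac{s_i}{|\mathcal G_i|}\,\Pi\mathbf 1_{U_i}.$$
Let $B$ be the set of vertices at which the estimate of some $p_i$ is below $1/2$. Replace $C$ by $C\setminus B$ and the singletons of $B$.

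The groups in each $\mathcal G_i$ are pairwise disjoint. The purpose of step 3 is to discard tokens whose PageRank mass is trapped in a small set. The remaining tokens still cover almost all of $C$, but they cannot cover the smaller side of a light cut.

**Claim 1.** A split cuts weight at most $2\xi\omega/\delta$, and both sides have volume at least $\delta\omega$.

*Proof.* The volume bound follows from the definitions of $\operatorname{lo}$ and $\operatorname{hi}$. By (2), $\operatorname{TV}(h_Y)\le\xi\omega+2\xi\cdot\omega/2=2\xi\omega$. Moreover,
$$\int_{\operatorname{lo}(Y)}^{\operatorname{hi}(Y)}\partial_C(\{h_Y\le\theta\})\,d\theta\le \operatorname{TV}(h_Y),$$
and the range of integration is longer than $\delta$. ∎

**Claim 2.** In a trim, $\operatorname{vol}(B)\le2000\Lambda^2\delta\omega$.

*Proof.* Consider any group $Y$ formed in step 1. At least $(1-\delta)\omega$ tokens have $\rho_Y\ge\operatorname{lo}(Y)-\xi$. Since $\mathbb E\rho_Y=1$, this gives $\operatorname{lo}(Y)\le1+3\delta$. No split occurred, so $\operatorname{hi}(Y)\le\operatorname{lo}(Y)+\delta<2$. Consequently
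$$|\rho_Y-\operatorname{lo}(Y)|\le2\delta\quad\text{on all but at most }2\delta\omega\text{ tokens}. \tag{4}$$

The group of level 0 has $\rho_Y\le2$ and mean 1. So (4) gives $\operatorname{lo}(Y)\ge1-6\delta$ for that group.

If $Y$ has halves $Y'$ and $Y''$, then $\rho_Y=(\rho_{Y'}+\rho_{Y''})/2$. Since $6\delta<1$, some token satisfies (4) for all three groups. Hence
$$\tfrac12\bigl(\operatorname{lo}(Y')+\operatorname{lo}(Y'')\bigr)\ge\operatorname{lo}(Y)-4\delta.$$
We keep the best halves, so the average of $\operatorname{lo}$ over $\mathcal G_i$ is at least $1-(6+4i)\delta$.

By (4) and the bound $\operatorname{lo}(Y)\le 1+3\delta$,
$$\mathbb E|\rho_Y-1|=2\,\mathbb E(1-\rho_Y)_+\le2\bigl(1-\operatorname{lo}(Y)+5\delta\bigr).$$
The average of $\mathbb E|\rho_Y-1|$ over $Y\in\mathcal G_i$ is therefore at most $30\Lambda\delta$.

Next we bound the discarded mass. On $O_Y$ we have $\rho_Y\ge4/3$, and so $\rho_Y\le4(\rho_Y-1)$. Every token $a\in Y\setminus Y^*$ has $\Pi\mathbf 1_{O_Y}(a)\ge1/10$. By symmetry of $\Pi$,
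$$\frac{s_i|Y\setminus Y^*|}{10}\le s_i\sum_{a\in Y}\Pi\mathbf 1_{O_Y}(a)=\sum_{b\in O_Y}\rho_Y(b)\le2\omega\,\mathbb E|\rho_Y-1|.$$
Thus $\mathbb E|s_i\Pi\mathbf 1_{Y^*}-1|\le21\,\mathbb E|\rho_Y-1|$. Averaging over $\mathcal G_i$ gives $\mathbb E|p_i-1|\le630\Lambda\delta$.

Every token of $B$ has $p_i\le2/3$ for some $i$. Markov's inequality, summed over at most $\Lambda$ levels, gives $\operatorname{vol}(B)\le1890\Lambda^2\delta\omega$. ∎

**Claim 3.** In a trim, every vertex set $X\subseteq C$ with $\operatorname{vol}(X)\le\omega/2$ and $\partial_C(X)\le\beta$ satisfies
$$\operatorname{vol}(X\setminus B)\le\tfrac12\operatorname{vol}(X)+84t\,\partial_C(X).$$

*Proof.* Assume $X\ne\emptyset$. Since $s_0<2$ and $s_\ell=\omega$, some level $i$ has $2\operatorname{vol}(X)\le s_i<4\operatorname{vol}(X)$.

Let $Y\in\mathcal G_i$ and $a\in Y^*$. Then $\Pi\mathbf 1_{O_Y}(a)\le1/8$. For every token $b\notin O_Y$ we have $s_i\Pi(a,b)\le\rho_Y(b)\le3/2$. Hence
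$$\Pi\mathbf 1_X(a)\le\frac18+\frac{3\operatorname{vol}(X)}{2s_i}\le\frac78.$$
Whether or not $a$ lies in $X$, it follows that
$$\Pi\mathbf 1_X(a)\le7\,|\Pi\mathbf 1_X(a)-\mathbf 1_X(a)|.$$

Outside $B$ we have $p_i\ge1/3$. Using the symmetry of $\Pi$, inequality (3), and $|\mathcal G_i|=\min(2^i,R)$, we obtain
$$\frac{\operatorname{vol}(X\setminus B)}3\le\sum_{b\in X}p_i(b)=\frac{s_i}{|\mathcal G_i|}\sum_{a\in U_i}\Pi\mathbf 1_X(a)\le\max\Bigl(2,\frac{4\operatorname{vol}(X)}R\Bigr)\cdot14t\,\partial_C(X).$$
The claim follows because $R\ge336t\beta$. ∎

### 3.3 Proof of Lemma 3

Start with the single cluster $V(J)$ and run $\Lambda$ phases. At the start of a phase, all clusters are active. In each round, inspect all active clusters simultaneously. The two sides of a split stay active, and the pieces of a trim become inactive. The phase ends when no cluster is active.

After the last phase, let $M$ consist of an arbitrary path through each cluster.

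**Cost.** By Claim 1, both sides of a split have at most $1-\delta$ times the volume of their parent. So a phase has at most $\Lambda/\delta$ rounds. A round computes $O(R\Lambda)$ estimates per cluster and evaluates $O(1/\xi)$ threshold cuts per cluster, with probes shared between clusters. The remaining operations are sorting and summing over at most $3N$ tokens. This gives the stated bounds.

**Property (a).** A trim cuts weight at most $\operatorname{vol}(B)$. By Claims 1 and 2, the total weight cut is at most
$$\Lambda\Bigl(\frac\Lambda\delta\cdot\frac{2\xi}\delta+2000\Lambda^2\delta\Bigr)\cdot3N=0.12N\le w(J)/4.$$

**Property (b).** Fix $S$ with $\partial_J(S)\le\beta$. Define
$$\Psi=\sum_C\min\bigl(\operatorname{vol}(C\cap S),\operatorname{vol}(C\setminus S)\bigr),$$
summed over the current clusters. Splitting a cluster never increases $\Psi$.

The clusters trimmed during one phase partition $V(J)$. Apply Claim 3 to the smaller side of $S$ in each of them. Singletons contribute zero to $\Psi$, so the phase replaces $\Psi$ by at most $\Psi/2+84t\,\partial_J(S)$.

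Initially $\Psi<2^{\Lambda-1}$. At the end, therefore, $\Psi<\frac12+168t\,\partial_J(S)$. Since $\Psi$ is a nonnegative integer, $\Psi\le336t\,\partial_J(S)$.

Every edge of $M$ crossing $S$ touches the smaller side in its cluster, and $M$ has maximum degree at most 2. So $\partial_M(S)\le2\Psi$, and we may take $\kappa=672t$. ∎

## 4. Normalizing the weights

**Lemma 4.** One can efficiently either find a cut of value zero, or do both of the following:

- compute $\lambda_0>0$ with $\lambda_0/n^2\le\lambda\le\lambda_0$;
- contract $G$ to total weight at most $n^3\lambda_0$, preserving every cut of value at most $2\lambda_0$.

*Proof.* On a PRAM, first test whether the positive-weight edges connect the graph. If they do, compute a maximum spanning tree, and let $\lambda_0$ be $n^2$ times its lightest weight. Every cut contains a tree edge, and the fundamental cut of the lightest tree edge has value at most $\lambda_0$. Now contract all edges heavier than $2\lambda_0$.

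With cut queries, given disjoint sets $A,B$, we can find a pair between them of weight at least $G(A,B)/n^2$ using $O(\log n)$ queries. Repeatedly halve one side and keep the half with the larger average weight per pair.

Use this search to grow a spanning tree from one vertex, always searching between the current vertex set and its complement. Let $\lambda_0$ be the least of the $n-1$ cut values encountered. If $\lambda_0=0$, we have a zero cut. Otherwise every tree edge weighs at least $\lambda_0/n^2$, so $\lambda\ge\lambda_0/n^2$.

While some vertex has weighted degree above $2n^2\lambda_0$, find an incident edge heavier than $2\lambda_0$ and contract it. The whole procedure uses $O(n\log n)$ queries. ∎

One of the $O(\log n)$ values $\tau=1.01^{-j}\lambda_0$ satisfies $\tau\le\lambda\le1.01\tau$. For now, assume we have this value, and divide all weights by it. Section 7 removes the assumption. Then $w(G)\le2n^5$.

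Call a cut $S$ *small* if $\partial_G(S)\le2$.

A probe of $G$ is efficient. This is immediate on a PRAM. With cut queries, write $f$ in binary. The answer at $z$ is then a linear combination of $O(\log n)$ values $G(\{z\},U)$.

While $D=w(G)/|V(G)|$ exceeds $2\kappa$, apply Lemma 3 to $G$ with $\beta=1$, and contract the components of $M$. Every small cut has $\partial_M(S)\le2\kappa/D<1$, so it survives. Each iteration divides the total weight by at least 4, so there are $O(\log n)$ iterations.

From now on, $G$ denotes the resulting graph and $V$ its vertex set. It retains all small cuts and satisfies
$$1\le\lambda\le1.01,\qquad w(G)\le2\kappa n. \tag{5}$$

## 5. From paths to a skeleton

**Lemma 5.** Let $V$ be linearly ordered, and let $q\ge100$ be a polylogarithmic integer. One can efficiently compute a multiple $K$ of $50q$, with $K=O(q^3\Lambda^3)$, and an unweighted multigraph $H_0$ on $V$ with $\tilde O(n)$ edges, such that
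$$\bigl|H_0(A,B)/K-G(A,B)\bigr|\le G(A,B)/100+1/q \tag{6}$$
whenever $A$ and $B$ are disjoint and each is a union of at most $q$ intervals.

*Proof.* Pad the order with empty positions until its length is a power of two. A *rectangle* is a product $I\times I'$ of dyadic intervals. There are at most $\Lambda$ dyadic lengths. Each product $A\times B$ in the statement is a disjoint union of at most $\Delta=4q^2\Lambda^2$ rectangles.

*Suppose first that $G$ is given explicitly.* Choose $K\ge2q\Delta c_0\Lambda$. Apply Fact A with one column per edge $e$, where $p_e$ is the fractional part of $Kw_e$. Use one row for each rectangle with disjoint sides that contains an edge. Each edge occurs in $O(\Lambda^2)$ rows, so the matrix can be built by sorting.

Put $\lfloor Kw_e\rfloor+x_e$ copies of $e$ into $H_0$. Summing (1) over the rectangles of $A\times B$ gives
$$\bigl|H_0(A,B)/K-G(A,B)\bigr|\le G(A,B)/200+1/(2q). \tag{7}$$

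*Now suppose we have only cut queries.* The *mass* of $I\times I'$ is the sum of the corresponding entries of the weighted adjacency matrix. Once the degrees are known, a mass costs $O(1)$ queries:

- If $I$ and $I'$ are disjoint, the mass is $G(I,I')$.
- Otherwise they are nested, say $I\subseteq I'$. The mass is then $\sum_{u\in I}\partial_G(\{u\})-G(I,V\setminus I')$.

Call a rectangle *heavy* if its mass is at least $\theta=1/(4q\Delta)$. First query the full square. Whenever a queried rectangle is heavy, query the at most four rectangles obtained by halving one of its sides. No rectangle is queried twice.

Rectangles with the same pair of side lengths are disjoint. So there are at most $2\Lambda^2w(G)/\theta$ heavy rectangles, which is $\tilde O(n)$ by (5).

Without further queries, choose any nonnegatively weighted graph $G'$ on $V$ that has all the queried masses. This is a linear feasibility problem, and $G$ itself is a solution.

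Every rectangle is either queried or contained in a queried rectangle that is not heavy. To see this, follow a chain of halvings from the full square to the rectangle, stopping at the first member that is not heavy. It follows that the masses of any rectangle in $G$ and $G'$ differ by at most $\theta$. Hence $|G'(A,B)-G(A,B)|\le1/(4q)$. Apply the explicit construction to $G'$. Then (7) for $G'$ implies (6).

In either model, apply (6) with $A=\{u\}$ and $B=V\setminus\{u\}$, and sum over $u$. This shows that $H_0$ has $O(K(w(G)+n))=\tilde O(n)$ edges. ∎

A *path system* is a partition of $V$ into *parts*, together with a path through the vertices of each part. Path edges need not be edges of $G$. The system is *$k$-thin* if every small cut is crossed by at most $k$ path edges in total.

**Lemma 6.** Let $k\ge1$ be a polylogarithmic integer. Given a $k$-thin path system, one can efficiently compute a polylogarithmic multiple $K$ of 50 and an unweighted multigraph $H$ on $V$ with $\tilde O(n)$ edges, such that:

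- **(i)** $\partial_H(X)\ge0.98K$ for every nonempty $X\ne V$ contained in one part;
- **(ii)** for every small cut $S$, at most $K(1.01\,\partial_G(S)+0.02)$ edges of $H$ cross $S$ and have both ends in the same part;
- **(iii)** $\partial_H(C)\le1.02K\,\partial_G(C)$ for every part $C$.

*Proof.* Order $V$ by concatenating the paths, and apply Lemma 5 with $q=100k$. Form $H$ by adding $K/q$ copies of every path edge to $H_0$.

(i) If at least $q$ path edges cross $X$, their copies alone contribute $K$. Otherwise $X$ and $V\setminus X$ form at most $q+2$ alternating runs, so each is a union of at most $q$ intervals. Then (6) and $\lambda\ge1$ give $\partial_H(X)\ge K(0.99-0.01)$.

(ii) The cut $S$ splits at most $k$ parts. For each such part $C$, apply (6) to $C\cap S$ and $C\setminus S$. Together these parts contribute at most $K(1.01\,\partial_G(S)+k/q)$ edges of $H_0$. The copies of path edges add at most $Kk/q$.

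(iii) This is trivial if $C=V$. Otherwise apply (6) to $C$ and $V\setminus C$, and use $\partial_G(C)\ge1$. No path edge leaves $C$. ∎

## 6. Merging paths by packing trees and collapsing fragments

In the next lemma, the cost depends on $k$ but the crossing bound $k_0$ does not.

**Lemma 7.** There is an integer $k_0=O(\kappa\Lambda)$ with the following property. Suppose we are given a $k$-thin path system with at least two parts, where $k$ is polylogarithmic. Let $W$ be the weight of the edges of $G$ between different parts. One can efficiently compute a set $M$ of fewer than $n$ vertex pairs such that:

- **(a)** $\partial_M(S)\le k_0$ for every small cut $S$;
- **(b)** after merging the parts connected by $M$, the weight between different parts is at most $W/2$.

*Proof.* Call an edge *external* if it joins different parts. Let $\nu(u)$ be the weight of the external edges of $G$ at $u$. Then $\nu(V)=2W$ and $W\ge\lambda\ge1$.

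**Step 1: pack trees.** Take $H$ and $K$ from Lemma 6. Add a new vertex $*$, and replace each external edge $uv$ of $H$ by two edges, joining $*$ to $u$ and to $v$. Call the resulting graph $H^*$. For nonempty $X\subseteq V$, Lemma 6(i) gives
$$\partial_{H^*}(X)=\sum_{\text{parts }C}\partial_H(X\cap C)\ge0.98K.$$

Apply Lemma 2 to $H^*$. Delete $*$ from the resulting trees to obtain forests $F_1,\dots,F_r$ on $V$. Each component of each forest lies within one part.

The number of components of $F_j$ equals the degree of $*$ in the $j$-th tree. By Lemma 6(iii), $*$ has degree at most $2.04KW$ in $H^*$. By Lemma 6(ii), a small cut is crossed by at most $2.04K$ edges of $H^*$ not incident with $*$. Since $2.1\cdot2.04<5$, Lemma 2 yields
$$\frac1r\sum_j\#\text{components}(F_j)\le5W,\qquad \frac1r\sum_j\partial_{F_j}(S)\le5\quad\text{for every small }S. \tag{8}$$

**Step 2: cut the forests into fragments.** Put $\gamma=200c_0\Lambda$. Call a vertex $u$ *big* if $\nu(u)\ge1/\gamma$. Every other vertex has $\nu(u)<1/60$.

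In each component of each $F_j$, list the non-big vertices in preorder. Put a vertex in bucket $\lfloor30s\rfloor$, where $s$ is the total $\nu$-weight preceding it in its list.

No bucket is skipped, and the first vertex of bucket $i$ has $s\in[i/30,\ i/30+1/60)$. Therefore every bucket has $\nu$-weight below $1/20$. Every bucket except the last in its list has $\nu$-weight above $1/60$.

Discard the last bucket of each list, and call the other buckets *fragments*. By (8), the discarded $\nu$-weight, averaged over $j$, is at most $5W/20=W/4$.

**Step 3: choose common representatives.** We find a small set $Z\subseteq V$ that meets every fragment of every forest.

Apply Fact A with one column per non-big vertex $u$, and $p_u=\gamma\nu(u)$. Use one row per fragment and one all-ones row. Let $Z$ consist of the selected vertices and all big vertices.

A fragment row has $\mu_i\ge\gamma/60>3c_0\Lambda$, so by (1) the fragment contains a selected vertex. Each big vertex has $\gamma\nu(u)\ge1$, so the all-ones row gives
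$$|Z|\le1.005\,\gamma\,\nu(V)+c_0\Lambda\le3\gamma W.$$

For each fragment of $F_j$, fix one of its vertices in $Z$, and let $\pi_j$ map the whole fragment to that vertex. Put $\pi_j(u)=u$ for big $u$. Leave $\pi_j$ undefined on discarded vertices. Whenever it is defined, $\pi_j(u)$ lies in the same part as $u$.

**Step 4: collapse the fragments.** Define a weighted graph $J$ on $Z$ as follows. For every $j$, and every external edge $uv$ of $G$ for which both images are defined, add an edge $\pi_j(u)\pi_j(v)$ of weight $G(u,v)/r$. No loops arise, since the images lie in different parts. By Step 2,
$$\tfrac34W\le w(J)\le W,\qquad D:=\frac{w(J)}{|Z|}\ge\frac1{4\gamma}.$$

Let $S$ be small. The edge $\pi_j(u)\pi_j(v)$ can cross $S$ only if $uv$ crosses $S$, or if $u$ or $v$ lies in a fragment of $F_j$ that $S$ splits. By Lemma 1, $S$ splits at most $2\partial_{F_j}(S)$ fragments of $F_j$. Each has $\nu$-weight below $1/20$. So (8) gives
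$$\partial_J(S)\le2+\frac{2\cdot5}{20}=2.5\le10\gamma D. \tag{9}$$

**Step 5: cluster.** Apply Lemma 3 to $J$ with $\beta=10\gamma$, and let $M$ be its output. By (9), property (a) holds with $k_0=10\gamma\kappa$.

For (b), consider an external edge $uv$ that is still external after merging. For each $j$, its copy was either omitted from $J$ or joins different components of $(Z,M)$. Otherwise $M$ would connect the part of $u$ to the part of $v$. Hence the remaining external weight is at most
$$\bigl(W-w(J)\bigr)+w(J)/4\le W/2.$$

**Cost.** The number $r$ is polylogarithmic. On a PRAM we build $J$ explicitly, with at most $rm$ edges, so all steps are efficient.

In the query model, computing $\nu$ takes $O(n)$ queries. Once $H$ and $\nu$ are known, Steps 1–3 need no queries. We never learn $J$, but we can probe it. The answer to a probe at $z$ is
$$\frac1r\sum_j\ \sum_{u:\,\pi_j(u)=z}\ \sum_v G(u,v)\,f(\pi_j(v)).$$
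Here $v$ ranges over the vertices outside the part of $u$ for which $\pi_j(v)$ is defined and lies in the probe class of $z$.

For fixed $j$ and $u$, this range is known. Writing $f$ in binary, the innermost sum costs $O(\log n)$ cut queries. There are at most $rn$ pairs $(j,u)$, so a whole probe costs $O(rn\log n)=\tilde O(n)$ queries. ∎

## 7. Proofs of the theorems

**Proof of Theorem 3.** Normalize $G$ as in Section 4, assuming first that $\tau$ is correct. Start with the path system in which every part is a single vertex. It is 1-thin.

In round $i$, as long as there are at least two parts, apply Lemma 7 to obtain a set $M_i$. Compute a spanning forest of $(V,M_1\cup\dots\cup M_i)$. The preorders of its trees form the next path system. By Lemmas 1 and 7(a), this system is $2ik_0$-thin.

The external weight starts at no more than $2\kappa n$ and at least halves in each round. It is at least 1 whenever there are two or more parts. So a single path remains after $O(\Lambda)$ rounds. Every path system along the way is $O(\Lambda k_0)$-thin, so every round is efficient.

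Apply Lemma 6 to the final path. By (i), the graph $H$ has minimum cut at least $0.98K$. Pack trees in $H$ using Lemma 2.

A cut of value at most $\frac43\lambda$ is small. By Lemma 6(ii), the average number of tree edges crossing it is at most
$$2.1\left(1.01\cdot\tfrac43\cdot1.01+0.02\right)<3.$$
So some tree crosses it at most twice.

To return to the original vertex set, replace each contracted vertex by a path through its members, and attach its tree edges to any one member. No small cut crosses these added paths.

Finally, run this procedure for all $O(\log n)$ candidate values of $\tau$. Impose on each run the resource bounds and the bound on the number of trees that hold for a correct value. Discard any run that exceeds these bounds or fails to produce spanning trees. Output the trees of all remaining runs. A run with a correct $\tau$ is among them. ∎

**Proof of Theorems 1 and 2.** If Lemma 4 finds a zero cut, return it. Otherwise compute the trees of Theorem 3. Apply Fact B to each tree and the original graph, and return the lightest cut found.

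Every candidate is a cut of the original graph, evaluated exactly. Some tree crosses a minimum cut at most twice, so the answer is a minimum cut. There are polylogarithmically many trees, so the whole procedure is efficient. ∎
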